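\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{informal}{Informal Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\rev}{\mathrm{Rev}}
\newcommand{\wel}{\mathrm{Wel}}
\newcommand{\prof}{\mathrm{Profit}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Reducing Optimal Auctions to Monopoly Pricing:\\ Many Bidders Are No Harder than One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cai, Daskalakis and Weinberg~\cite{CDW12b,CDW13} reduced multi-dimensional revenue maximization to welfare maximization in time polynomial in the number of bidder types. That number is typically exponential in the number of items, or infinite. We show that the dependence on it can be confined to a problem with \emph{one} buyer. For any downwards-closed feasibility constraints and any independent bounded priors given by samples, we compute an exactly Bayesian incentive compatible auction with revenue $\opt-\zeta$. The algorithm calls a welfare maximizer and a solver for the classical problem of a monopolist with convex production costs. The number of calls is polynomial in $1/\zeta$ and the numbers of bidders and items, whatever the number of types. Earlier reductions from many multi-item bidders to one either lose a constant factor or enumerate the types.

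The reduction tolerates approximate solvers. For unconstrained additive bidders it turns a PTAS for one buyer into a PTAS for any number of bidders. If the solver accepts type-dependent costs, then an $\alpha$-approximation for welfare and a $\beta$-approximation for one buyer give revenue $\alpha\beta\,\opt-\zeta$. Along the way we obtain an algorithmic Border's theorem for arbitrary type spaces.
\end{abstract}

\section{Introduction}\label{sec:intro}

A seller who auctions several items faces two difficulties. She must screen each bidder, whose private information is multi-dimensional, and she must ration the items among the bidders. With one item the two tasks separate. Bulow and Roberts~\cite{BR89} observed that Myerson's optimal auction~\cite{Myerson81} treats each bidder as a monopoly market of its own, and then awards the item by comparing marginal revenues. We ask whether the tasks also separate in the following general problem.

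\medskip\noindent\fbox{\begin{minipage}{0.97\textwidth}
\textbf{Multi-Dimensional Mechanism Design Problem (MDMDP).} There are $n$ items and $m$ additive bidders, whose value vectors are drawn independently from $\D_1,\ldots,\D_m$. One bidder's values may be arbitrarily correlated across items. A set system $\F$ specifies the permitted allocations, and encodes all supply and demand constraints. Find a Bayesian incentive compatible (BIC), individually rational mechanism that respects $\F$ and has the largest possible expected revenue, $\opt$.
\end{minipage}}\medskip

Cai, Daskalakis and Weinberg solve MDMDP with black-box access to an exact~\cite{CDW12b} or approximate~\cite{CDW13} welfare algorithm for $\F$. Their programs have variables for every type, and already $n$ independent two-point values give $2^n$ types. Some price for large type spaces is unavoidable, since even for one buyer exponentially many samples may be needed~\cite{DHN14}. The question is whether competition adds to this price. So far single-buyer results have been extended to many bidders case by case, or through reductions that lose a constant factor~\cite{Alaei14,Yao15}.

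We show that competition costs only polynomial time. The single-buyer problem we reduce to is the standard model of nonlinear pricing~\cite{MR78,RC98}.

\medskip\noindent\fbox{\begin{minipage}{0.97\textwidth}
\textbf{Monopoly Problem.} One buyer has values drawn from $\D_i$, and may receive any set that $\F$ allows bidder $i$ to receive alone. A lottery with marginal probabilities $x\in[0,1]^n$ costs the seller $c(x)$, where $c$ is convex and nondecreasing. Find a menu of priced lotteries that maximizes expected price minus cost.
\end{minipage}}\medskip

\begin{informal}\label{inf:main}
For every downwards-closed $\F$, and all priors on $[0,1]^n$ given by samples, an exactly BIC mechanism with revenue $\opt-\zeta$ can be found and run using $\poly(n,m,1/\zeta)$ calls to a welfare maximizer and to an FPTAS for the Monopoly Problem. The reduction does not depend on the number of types.
\end{informal}

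The solver is always called on one of the original priors, and the cost does not depend on the buyer's type. So whatever structure a prior has remains available to the solver. In the most common settings much less than an FPTAS is needed.

\begin{informal}\label{inf:ptas}
Suppose the only constraint is that each item is sold at most once. Then a $(1-\Theta(\epsilon^6))$-approximation for one buyer gives revenue $(1-\epsilon)\opt-\zeta$ for any number of bidders. If bidders have demand constraints and interact through $K$ packing constraints, then relative error $\Theta(\epsilon^3/\log(nmK/\epsilon\zeta))$ for one buyer suffices. This includes unit-demand bidders.
\end{informal}

If the solver accepts linear costs that depend on the buyer's type, as an insurer's costs do, then both black boxes may be arbitrary approximation algorithms.

\begin{informal}\label{inf:ab}
For every downwards-closed $\F$, an $\alpha$-approximation for welfare and a $\beta$-approximation for one buyer with type-dependent costs give an exactly BIC mechanism with revenue $\alpha\beta\,\opt-\zeta$, using $\poly(n,m,1/\zeta)$ calls.
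\end{informal}

With explicitly listed types this last single-buyer problem is a linear program. Thus the case $\beta=1$ contains the main guarantee of~\cite{CDW13} for downwards-closed $\F$. Formal statements are in Section~\ref{sec:theorems}, together with an unconditional algorithm for a setting with exponentially many types. Unlike~\cite{CDW13}, we use downwards closure throughout. Like~\cite{DHKN17,COVZ21}, we obtain exact incentive compatibility by sampling from the priors when the mechanism is run.

\subsection{Approach and Techniques}

Lagrangian duality splits MDMDP into a welfare problem and one problem per bidder. The multipliers are \emph{virtual transformations} $\phi_i$, which assign a vector in $\R^n$ to each type of bidder $i$. There are three obstacles to using this split.

First, the multipliers cannot be written down. We run gradient descent on them in function space and store only the sampled opponents from each round. The virtual value of a new type is found by replaying the descent for that type alone. This gives feasibility on average over types, which is too weak for incentives, because a bidder can report a rare type. We repair it by detecting the rare underserved types and serving them alone (Section~\ref{sec:border}).

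Second, the problem for bidder $i$ has the type-dependent cost $\phi_i(t_i)\cdot x$. But the other bidders are affected only by what $i$ receives. We make this precise by replacing $\F$ with a smooth penalty. The virtual value then equals the gradient of a convex \emph{opportunity cost} $c_i$, evaluated at the bidder's interim allocation (Section~\ref{sec:costs}). Any menu with higher monopoly profit under $c_i$ is therefore a direction of improvement for the whole auction, and we can run local search.

Third, a local optimum can be poor. If $\F$ lets the seller serve only one of two large teams, no single member of the losing team is worth displacing the winners. We isolate a property of the penalty, which we call \emph{stability}, under which the gains from separate small moves add up to the gain from a joint move. The size of the move that a penalty tolerates determines how inaccurate the solver may be (Section~\ref{sec:revenue}).

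\subsection{Related Work}

\subsubsection{Optimal Mechanism Design}
Algorithms polynomial in the number of types were built on Border's theorem~\cite{Border91} and its extensions~\cite{AFHHM12,CDW12a,CDW12b,CDW13}. Bhalgat, Gollapudi and Munagala~\cite{BGM13} rederive them by multiplicative weights, and our Lemma~\ref{lem:descent} is a function-space version of their decoupling. Bernoulli factories were brought to mechanism design in~\cite{DHKN17} and applied to revenue in~\cite{COVZ21}. The final thinning step of our Lemma~\ref{lem:exact} is the one used in~\cite{BMMP24}.

For succinct priors, exact optimization is \#P-hard with one buyer~\cite{DDT14}. There are approximation schemes for one unit-demand buyer (in quasi-polynomial time)~\cite{KMSSW19} and, very recently, for one additive buyer~\cite{LSX26}, both with independent items. They are stated without production costs, so they do not plug into our theorems as they stand.

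\subsubsection{Reductions from Many Bidders to One}
Alaei~\cite{Alaei14} relaxes supply constraints to hold in expectation, and loses a factor of two for unit supply. Yao's reduction~\cite{Yao15} loses a larger constant and assumes independent items, but gives dominant strategy mechanisms. The reduction of Alaei, Fu, Haghpanah, Hartline and Malekian~\cite{AFHHM12} is lossless and allows very general preferences. It requires the bidders to interact only through a matroid constraint on who is served, and it enumerates the types. The marginal revenue approach of~\cite{AFHH13} also concerns such service constraints, and is exact under a linearity assumption. Closest in spirit to our convex costs is the work of Kolesnikov, Sandomirskiy, Tsyvinski and Zimin~\cite{KSTZ22}. For i.i.d.\ unconstrained additive bidders they rewrite the auction as a monopolist's problem with a majorization constraint, and solve it numerically by discretizing the types.

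\subsubsection{Optimization Tools}
We use online gradient descent~\cite{Zinkevich03}, multiplicative weights~\cite{FS97}, Frank--Wolfe steps~\cite{FW56} and exponential penalties for packing~\cite{PST95}. Representing a dual function through past samples is familiar from stochastic optimal transport~\cite{GCPB16}. Summing unilateral moves toward an optimum is the pattern of smoothness arguments for the price of anarchy~\cite{Roughgarden15}.

\section{Preliminaries and Notation}\label{sec:prelim}

\subsection{MDMDP}
Bidder $i$ has a type $t_i\in T_i\subseteq[0,1]^n$, drawn from $\D_i$, and we access $\D_i$ by sampling. Let $N=mn$. A vector $y\in\R^N$ consists of blocks $y_1,\ldots,y_m\in\R^n$. We write $|y|$ for the Euclidean norm and $y^+$ for the coordinatewise positive part.

The set $\F\subseteq\{0,1\}^N$ is downwards-closed, and $P$ is its convex hull. Their projections on block $i$ are $\F_i$ and $P_i$. We ignore coordinates that are never allocated, so every unit vector lies in $\F$. For a polytope $P^+$ with $P\subseteq P^+\subseteq[0,1]^N$, a possibly randomized algorithm $A$ is an \emph{$\alpha$-approximation relative to $P^+$} if for all $w\ge0$ it outputs $A(w)\in\F$ with $\E[w\cdot A(w)]\ge\alpha\max_{X\in P^+}w\cdot X$. Unless we say otherwise, $P^+=P$.

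For tuples of functions $\phi_i,\psi_i:T_i\to\R^n$, write $\phi(t)=(\phi_1(t_1),\ldots,\phi_m(t_m))$ and
\[
\ip{\phi}{\psi}=\sum_i\E[\phi_i(t_i)\cdot\psi_i(t_i)],\qquad \|\phi\|^2=\ip\phi\phi,\qquad \|\phi\|_1=\sum_{i,j}\E|\phi_{ij}(t_i)|.
\]
The tuples with $\|\phi\|<\infty$ form a Hilbert space $\mathcal H$. A \emph{rule} is a square-integrable map $Y$ from type profiles to $\R^N$; a randomized rule is identified with its mean. Its \emph{reduced form} is $\bar Y_i(t_i)=\E_{t_{-i}}[Y_i(t)]$. Note that $\E[\phi(t)\cdot Y(t)]=\ip{\phi}{\bar Y}$.

A \emph{menu} for bidder $i$ is a map $M_i=(\pi_i,p_i):T_i\to P_i\times[0,n]$ such that
\[
t_i\cdot\pi_i(t_i)-p_i(t_i)\ \ge\ \max\{0,\ t_i\cdot\pi_i(t_i')-p_i(t_i')\}\qquad\text{for all }t_i,t_i'\in T_i.
\]
Menus form a convex set containing zero. Let $\rev(M_i)=\E[p_i]$. For a tuple of menus let $\rev(M)=\sum_i\rev(M_i)$, which is at most $N$.

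A mechanism whose interim allocations and payments are menus is BIC and interim individually rational (IR). Conversely, the interim rules of a BIC and IR mechanism become menus once each bidder's payments are raised, if necessary, to have nonnegative infimum. We write $X^*$ for the allocation rule of an optimal mechanism, with values in $P$, and $M_i^*=(\pi_i^*,p_i^*)$ for its menus. If the supremum is not attained, our bounds apply along a maximizing sequence.

\subsection{Single-Buyer Solvers}
For a convex nondecreasing $c$ with $c(0)=0$, let $\prof_c(M_i)=\E[p_i(t_i)-c(\pi_i(t_i))]$.

\begin{definition}
A \emph{$(\beta,\tau)$-solver} for bidder $i$ takes oracle access to $c$ and $\nabla c$, and returns a menu with profit at least $\beta\sup_{M_i}\prof_c(M_i)-\tau$. The menu is given as a procedure, which may query $c$. On input $t_i$ it outputs $(\pi_i(t_i),p_i(t_i))$, and it can sample from a lottery over $\F_i$ with mean $\pi_i(t_i)$.

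A \emph{$(\beta,\tau)$-solver for type-dependent costs} is defined in the same way for the objective $\E[p_i(t_i)-\phi_i(t_i)\cdot\pi_i(t_i)]$, given oracle access to $\phi_i:T_i\to[0,W]^n$. On input $t_i$, its menu may query $\phi_i$ only at $t_i$.
\end{definition}

In our theorems, $1/\tau$, $W$ and the Lipschitz constant of $\nabla c$ are polynomial in the parameters of the theorem. We write $rt_B$ for the time a solver needs on such inputs to produce a menu or to evaluate it once, and $rt_A$ for the time of a call to $A$. Our algorithms look at a type only by evaluating menus on it. If a solver can fail, its failure probabilities are added to ours.

\section{Border's Theorem without Enumerating Types}\label{sec:border}

For $\phi\ge0$ let $\wel(\phi)=\E[\max_{X\in P^+}\phi(t)\cdot X]$ be the optimal virtual welfare. The reduced form of every feasible mechanism satisfies $\ip\phi\pi\le\wel(\phi)$. These are Border's inequalities, in the general form of~\cite{CDW12b}.

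\begin{definition}
A tuple $\pi$ is \emph{$\xi$-feasible} if $\ip\phi\pi\le\wel(\phi)+\xi$ whenever every $\phi_i$ takes values in $[0,1]^n$.
\end{definition}

In particular, if $X$ is a rule with values in $P^+$, then every $\pi$ is $\|(\pi-\bar X)^+\|_1$-feasible. We show that nearly feasible menus can be implemented. The first lemma does so on average over types, and allows the target to move. Proofs for this section are in Appendix~\ref{app:border}.

\begin{lemma}\label{lem:descent}
Let $W\ge1$ and $\xi,\eta>0$. There is a procedure with $J=\poly(N,W,1/\xi,\log1/\eta)$ rounds that behaves as follows. In round $r$ it announces functions $\phi_i^r:T_i\to[0,W]^n$, and is then given arbitrary functions $\pi_i^r:T_i\to[0,1]^n$. Let $\pi$ be the average of the $\pi^r$, and let $Y(t)=A(\phi^r(t))$ for a uniformly random $r$. With probability at least $1-\eta$,
\begin{equation}\label{eq:descent}
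W\,\|(\alpha\pi-\bar Y)^+\|_1\ \le\ \frac{\alpha}{J}\sum_{r=1}^J\Big(\ip{\phi^r}{\pi^r}-\wel(\phi^r)\Big)+\xi .
\end{equation}
The value $\phi_i^r(t_i)$ is computed from $\pi_i^1(t_i),\ldots,\pi_i^{r-1}(t_i)$ with $r-1$ calls to $A$.
\end{lemma}

The second lemma turns a small average shortfall into equality at every type. Put
\[
\xi_0(\epsilon)=\Big(\frac{\epsilon}{2N(m+4)}\Big)^2 .
\]

\begin{lemma}\label{lem:exact}
Let $M_i=(\pi_i,p_i)$ be menus, and let $Y$ be a randomized rule into $\F$ with $\|(\pi-\bar Y)^+\|_1\le\xi_0(\epsilon)$. There is a feasible mechanism whose interim allocations and payments equal $(1-\epsilon)M_i$ at every type. It uses $\poly(N,1/\epsilon)$ samples and calls to $Y$ and the menus, in expectation.
\end{lemma}

\begin{proposition}\label{prop:border}
Let $M$ be a tuple of menus whose allocations are $\xi_0(\epsilon)/2$-feasible. With probability $1-\eta$ we can construct a feasible mechanism whose menus are exactly $(1-\epsilon)\alpha M$. Constructing and running it take $\poly(N,1/\epsilon,\log1/\eta)$ samples and calls to $A$ and the menus, in expectation.
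\end{proposition}

\section{Opportunity Costs}\label{sec:costs}

We now replace the feasibility constraints by a penalty, and show that the penalty looks to each bidder like a production cost. Proofs are in Appendix~\ref{app:costs}.

\begin{definition}
Let $Q$ be a downwards-closed polytope with $P\subseteq Q\subseteq[0,1]^N$. Let $\Phi:Q\to\R$ be continuous, convex and nondecreasing, with $\Phi(0)=0$, and let $L\ge2$. The \emph{penalty} given by $(Q,\Phi,L)$ is
\begin{equation}\label{eq:penalty}
R(y)=\min_{u\in Q}\Big\{\Phi(u)+\frac L2|y-u|^2\Big\}+\frac{|y|^2}{2L},\qquad y\in\R^N .
\end{equation}
We write $u(y)$ for the minimizer, and put $\Lambda=2L$.
\end{definition}

Call a differentiable function $f$ on a Hilbert space \emph{regular} if $f(0)=0$, $\nabla f(0)=0$, and for all $x,d$,
\[
\frac{|d|^2}{2\Lambda}\le f(x+d)-f(x)-\nabla f(x)\cdot d\le\frac{\Lambda|d|^2}{2}.
\]
We use the following standard facts~\cite{BC17}. The conjugate $f^*(w)=\max_x\{w\cdot x-f(x)\}$ of a regular function is regular. The maps $\nabla f$ and $\nabla f^*$ are mutually inverse and $\Lambda$-Lipschitz. The map $x\mapsto x-\nabla f(x)/\Lambda$ is $(1-\Lambda^{-2})$-Lipschitz.

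Let $h=R^*$. This is a smoothed optimal welfare, and $\nabla h(w)$ is the corresponding allocation for weights $w$. For a bidder $i$, and a distribution $\nu$ of the other bidders' weights with finite second moment, define
\[
G_\nu(z)=\E_{w_{-i}\sim\nu}\big[h(z,w_{-i})-h(0,w_{-i})\big],\qquad c_\nu=G_\nu^* .
\]

\begin{lemma}\label{lem:regular}
The functions $R$, $h$, $G_\nu$ and $c_\nu$ are regular, and $c_\nu$ is nondecreasing on $[0,1]^n$.
\end{lemma}

So $c_\nu$ is a legal input for the Monopoly Problem. The joint cost of all the bidders' interim allocations is the function $C=\Psi^*$ on $\mathcal H$, where $\Psi(\phi)=\E[h(\phi(t))]$. The next lemma relates the two costs. Part (b) says that virtual value equals marginal cost.

\begin{lemma}\label{lem:costs}
The functions $\Psi$ and $C$ are regular. Given $\pi\in\mathcal H$, let $\phi=\nabla C(\pi)$ and $Y(t)=\nabla h(\phi(t))$. Let $c_i^\pi=c_\nu$, where $\nu$ is the distribution of $\phi_{-i}(t_{-i})$. Then:
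\begin{enumerate}
\item[(a)] $\bar Y=\pi$ and $C(\pi)=\E[R(Y)]$.
\item[(b)] $\phi_i(t_i)=\nabla c_i^\pi(\pi_i(t_i))$ almost surely.
\item[(c)] If a rule $Y'$ agrees with $Y$ outside block $i$, then
$\E[c_i^\pi(\bar Y'_i)-c_i^\pi(\pi_i)]\le\E[R(Y')-R(Y)]$.
\end{enumerate}
\end{lemma}

\section{Maximizing Revenue One Buyer at a Time}\label{sec:revenue}

Given a penalty and $(1-\delta,\tau)$-solvers, we run the local search of Figure~\ref{fig:search}. Its first step is implemented in Section~\ref{sec:runtime}. Proofs for this section are in Appendix~\ref{app:revenue}.

\begin{figure}[ht]
\fbox{\begin{minipage}{0.97\textwidth}
Start with all menus $M_i=(\pi_i,p_i)$ equal to zero. Let $\gamma=\tau/(\Lambda n)$, and repeat:
\begin{enumerate}
\item For each $i$, find a finitely supported $\nu$ such that $\hat c_i=c_\nu$ is within $\tau/4$ of $c_i^\pi$ on $[0,1]^n$.
\item Call bidder $i$'s solver on $\hat c_i$, obtaining a menu $M_i'$. By sampling, estimate $\prof_{\hat c_i}(M_i')-\prof_{\hat c_i}(M_i)$ to within $\tau/2$.
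\item If the estimate is at least $2\tau$ for some $i$, replace $M_i$ by $(1-\gamma)M_i+\gamma M_i'$ for one such $i$. Otherwise output $M$.
\end{enumerate}
\end{minipage}}
\caption{Local search over menus.}\label{fig:search}
\end{figure}

\begin{definition}
For $y\in\R^N$ and $X\in P$, let $y^{(i)}$ be $y$ with block $i$ replaced by $(1-\rho)y_i+\rho X_i$. The penalty $R$ is \emph{$(\rho,\sigma)$-stable} if for all such $y$ and $X$,
\[
\sum_{i=1}^m\big(R(y^{(i)})-R(y)\big)\le\rho\sigma .
\]
\end{definition}

\begin{proposition}\label{prop:search}
Let $R$ be $(\rho,\sigma)$-stable, and suppose the estimates in Figure~\ref{fig:search} have the stated accuracy. The search stops after at most $2\Lambda nN/\tau^2$ updates, and its output satisfies
\begin{equation}\label{eq:revenue}
\rev(M)\ \ge\ \Big(1-\frac\delta\rho\Big)\opt-\sigma-\frac{5m\tau}{\rho}.
\end{equation}
Moreover, with $Y$ as in Lemma~\ref{lem:costs}, the rule $U=u(Y)$ takes values in $Q$ and satisfies
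\begin{equation}\label{eq:feasible}
\E[\Phi(U)]\le\rev(M),\qquad \|\pi-\bar U\|_1\le N\sqrt{2/L}.
\end{equation}
\end{proposition}

We want penalties steep enough that \eqref{eq:feasible} implies feasibility, yet stable for large $\rho$. We give one for general $\F$ and one for each of the following settings.

A \emph{packing setting} comes with a relaxation $P^+=\{y\in\prod_iP_i:\ a_k\cdot y\le1,\ k=1,\ldots,K\}$ of $P$, where the vectors $a_k\ge0$ are given explicitly. In the \emph{additive setting}, $\F$ consists of all allocations that award each item at most once. There we write $\ell_j(y)=\sum_iy_{ij}$ for the load on item $j$.

\begin{lemma}\label{lem:stable}
The following penalties are $(\rho,\sigma)$-stable.
\begin{enumerate}
\item[(i)] For any $\F$: take $Q=P$ and $\Phi=0$, with $\rho=1/L^2$ and $\sigma=2N/L$.
\item[(ii)] For a packing setting and $\epsilon,s\in(0,1/2]$: let $b=2\ln(1/s)/\epsilon$, and define $f$ by $f(0)=0$ and $f'(\ell)=s\exp(b\min\{\ell-1-\epsilon,\epsilon\})$. Take $Q=\prod_iP_i$ and $\Phi(u)=\sum_kf(a_k\cdot u)$, with $\rho=\epsilon/(4b)$ and $\sigma=2Ks+N/(2L)$.
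\item[(iii)] For the additive setting and weights $S_j\ge0$: let $f(\ell)=((\ell-1)^+)^2$. Take $Q=[0,1]^N$ and $\Phi(u)=\sum_jS_jf(\ell_j(u))$, with any $\rho\in(0,1]$ and $\sigma=3\rho\sum_jS_j+N/(2L)$.
\end{enumerate}
\end{lemma}

Penalty (iii) allows constant $\rho$, but it will only force the expected overload of an item below a small constant. Because the bidders are independent, this is enough.

\begin{lemma}\label{lem:overload}
In the additive setting, let $U$ be a rule into $[0,1]^N$ with $\E[(\ell_j(U)-1)^+]\le\epsilon^2$ for every $j$. Then $(1-\epsilon)\bar U$ is $0$-feasible.
\end{lemma}

\section{Runtime}\label{sec:runtime}

\paragraph{Finite-dimensional computations.} Assume that we can optimize linear functions over $Q$. Computing $h(w)$, $\nabla h(w)$ and $u(\nabla h(w))$ means maximizing a strongly concave function of $(y,u)\in\R^N\times Q$. The ellipsoid method does this in time polynomial in the number of bits of precision~\cite{GLS88}. For finitely supported $\nu$, computing $c_\nu$ and $\nabla c_\nu$ is a further strongly concave maximization in $\R^n$.

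We describe these computations as exact. In fact we round all virtual values to a fixed polynomial number of bits, and absorb the exponentially small errors in the inverse-polynomial sampling errors. The cost handed to a solver is defined by the stored, rounded weights, so it is exactly convex.

\paragraph{Learning the opportunity costs.} The cost $c_i^\pi$ is defined through $\nabla C(\pi)$, which solves an infinite-dimensional problem. It can nevertheless be learned. The proof is in Appendix~\ref{app:runtime}.

\begin{lemma}\label{lem:learn}
Given functions $\pi_i:T_i\to[0,1]^n$, we can find finitely supported distributions whose costs $\hat c_i$ satisfy, with probability $1-\eta$,
\[
|\nabla\hat c_i(x)-\nabla c_i^\pi(x)|\le\xi\qquad\text{for all }i\text{ and all }x\in[0,1]^n .
\]
This takes $\poly(N,L,1/\xi,\log1/\eta)$ samples and evaluations of $\pi$ and $\nabla h$.
\end{lemma}

Both costs vanish at $0$, so they differ by at most $\sqrt n\,\xi$ on the cube. This implements Step 1 of Figure~\ref{fig:search}. Step 2 estimates means of variables bounded by $O(\Lambda n)$. Hence the search makes $\poly(N,L,1/\tau,\log1/\eta)$ calls, and all its estimates are accurate with probability $1-\eta$. Each menu it maintains is a mixture of polynomially many solver outputs. Each cost is a stored list of weight vectors, so calls are never nested.

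Finally, $\nabla h$ is $\Lambda$-Lipschitz and the proximal map $u(\cdot)$ is $1$-Lipschitz. By Lemmas~\ref{lem:costs}(b) and~\ref{lem:learn}, we can therefore evaluate the rule $U$ of Proposition~\ref{prop:search} to any inverse-polynomial accuracy.

\section{Formal Theorem Statements}\label{sec:theorems}

Throughout, $\F$ is downwards-closed, the $\D_i$ are arbitrary independent distributions on $[0,1]^n$ given by samples, and $\epsilon,\zeta,\eta\in(0,1/2)$. We say that revenue $V$ is \emph{efficiently obtainable} if an algorithm outputs, with probability at least $1-\eta$, a feasible, exactly BIC, interim IR mechanism with revenue at least $V$. The algorithm, and in expectation the mechanism, must run in time polynomial in $n$, $m$, $1/\zeta$, $\log1/\eta$, $rt_A$ and $rt_B$, and in $1/\epsilon$ and the description of the $a_k$ where these appear. In each statement $\tau$ is a suitable inverse polynomial in $n,m,1/\zeta$ (and $1/\epsilon$, $K$). Proofs are in Appendix~\ref{app:theorems}.

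\begin{theorem}\label{thm:main}
Given an exact welfare algorithm for $\F$ and a $(1-\tau,\tau)$-solver for each bidder, revenue $\opt-\zeta$ is efficiently obtainable.
\end{theorem}

\begin{theorem}\label{thm:packing}
Consider a packing setting in which linear functions can be optimized over each $P_i$ in polynomial time. Let $A$ be an $\alpha$-approximation relative to $P^+$. There is $\delta=\Theta(\epsilon^3/\log(NK/\epsilon\zeta))$ such that, given $(1-\delta,\tau)$-solvers, revenue $(1-\epsilon)\alpha\,\opt-\zeta$ is efficiently obtainable.
\end{theorem}

For unit supplies and unit-demand or matroid demand constraints, matroid intersection gives $P^+=P$, $K=n$ and $\alpha=1$.

In the additive setting we can remove the logarithm, and the costs as well. A \emph{slicing} of $\D_i$ is given by an integer $k$ and numbers $s_{jl}\ge0$, all polynomially bounded. It is the prior of one additive buyer with $nk$ items, who values item $(j,l)$ at $(t_{ij}-s_{jl})/k$, where $t_i\sim\D_i$. These values may be negative.

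\begin{theorem}\label{thm:additive}
In the additive setting there is $\delta=\Theta(\epsilon^6)$ such that, given $(1-\delta,\tau)$-solvers, revenue $(1-\epsilon)\opt-\zeta$ is efficiently obtainable. The solvers are called only on separable costs $c(x)=\sum_jc_j(x_j)$. They can be replaced by any algorithm that, for slicings of the $\D_i$, finds a single-buyer mechanism with nonnegative prices and revenue at least $1-\delta$ times the optimum, less $\tau/2$.
\end{theorem}

\begin{theorem}\label{thm:ab}
Given an $\alpha$-approximate welfare algorithm for $\F$ and a $(\beta,\tau)$-solver for type-dependent costs for each bidder, revenue $\alpha\beta\,\opt-\zeta$ is efficiently obtainable.
\end{theorem}

Apart from the statement about slicings, the proofs use only that each bidder's menus form a convex set containing zero. So they also hold with budgets on interim payments, or when some misreports are impossible, provided $\opt$ and the solvers refer to the same class of menus.

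For example, suppose that bidder $i$'s type includes a feature vector $z_i$, which the seller observes and the other bidders do not. Suppose that conditioned on $z_i$ her value vector has at most $k$ possibilities, which can be listed with their probabilities in polynomial time. There may be exponentially many types.

\begin{corollary}\label{cor:features}
In this setting, given an exact welfare algorithm, revenue $\opt-\zeta$ is efficiently obtainable, with $rt_B$ polynomial in $k$ and the other parameters. The running time does not depend on the number of possible feature vectors.
\end{corollary}

\begin{thebibliography}{99}\small\setlength{\itemsep}{0pt}
\bibitem{Alaei14} S.~Alaei. Bayesian combinatorial auctions: Expanding single buyer mechanisms to many buyers. \emph{SIAM J. Comput.}, 43(2), 2014.
\bibitem{AFHH13} S.~Alaei, H.~Fu, N.~Haghpanah, J.~Hartline. The simple economics of approximately optimal auctions. \emph{FOCS}, 2013.
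\bibitem{AFHHM12} S.~Alaei, H.~Fu, N.~Haghpanah, J.~Hartline, A.~Malekian. Bayesian optimal auctions via multi- to single-agent reduction. \emph{EC}, 2012.
\bibitem{BC17} H.~Bauschke, P.~Combettes. \emph{Convex Analysis and Monotone Operator Theory in Hilbert Spaces}. Springer, 2nd ed., 2017.
\bibitem{BGM13} A.~Bhalgat, S.~Gollapudi, K.~Munagala. Optimal auctions via the multiplicative weight method. \emph{EC}, 2013.
\bibitem{BMMP24} K.~Bhawalkar, M.~Mertzanidis, D.~Mohan, A.~Psomas. Mechanism design via the interim relaxation. arXiv:2407.12699, 2024.
\bibitem{Border91} K.~Border. Implementation of reduced form auctions: A geometric approach. \emph{Econometrica}, 59(4), 1991.
\bibitem{BR89} J.~Bulow, J.~Roberts. The simple economics of optimal auctions. \emph{J. Political Economy}, 97(5), 1989.
\bibitem{CDW12a} Y.~Cai, C.~Daskalakis, S.~M. Weinberg. An algorithmic characterization of multi-dimensional mechanisms. \emph{STOC}, 2012.
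\bibitem{CDW12b} Y.~Cai, C.~Daskalakis, S.~M. Weinberg. Optimal multi-dimensional mechanism design: Reducing revenue to welfare maximization. \emph{FOCS}, 2012.
\bibitem{CDW13} Y.~Cai, C.~Daskalakis, S.~M. Weinberg. Reducing revenue to welfare maximization: Approximation algorithms and other generalizations. \emph{SODA}, 2013.
\bibitem{COVZ21} Y.~Cai, A.~Oikonomou, G.~Velegkas, M.~Zhao. An efficient $\varepsilon$-BIC to BIC transformation and its application to black-box reduction in revenue maximization. \emph{SODA}, 2021.
\bibitem{DDT14} C.~Daskalakis, A.~Deckelbaum, C.~Tzamos. The complexity of optimal mechanism design. \emph{SODA}, 2014.
\bibitem{DHN14} S.~Dughmi, L.~Han, N.~Nisan. Sampling and representation complexity of revenue maximization. \emph{WINE}, 2014.
\bibitem{DHKN17} S.~Dughmi, J.~Hartline, R.~Kleinberg, R.~Niazadeh. Bernoulli factories and black-box reductions in mechanism design. \emph{STOC}, 2017.
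\bibitem{FW56} M.~Frank, P.~Wolfe. An algorithm for quadratic programming. \emph{Naval Res. Logist. Quart.}, 3, 1956.
\bibitem{FS97} Y.~Freund, R.~Schapire. A decision-theoretic generalization of on-line learning and an application to boosting. \emph{JCSS}, 55(1), 1997.
\bibitem{GCPB16} A.~Genevay, M.~Cuturi, G.~Peyr\'e, F.~Bach. Stochastic optimization for large-scale optimal transport. \emph{NeurIPS}, 2016.
\bibitem{GLS88} M.~Gr\"otschel, L.~Lov\'asz, A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem{KSTZ22} A.~Kolesnikov, F.~Sandomirskiy, A.~Tsyvinski, A.~Zimin. Beckmann's approach to multi-item multi-bidder auctions. arXiv:2203.06837, 2022.
\bibitem{KMSSW19} P.~Kothari, D.~Mohan, A.~Schvartzman, S.~Singla, S.~M. Weinberg. Approximation schemes for a unit-demand buyer with independent items via symmetries. \emph{FOCS}, 2019.
\bibitem{LSX26} T.~Lin, Y.~Shi, H.~Xie. Computing near-optimal auctions with linear-size menus. arXiv:2612.30903, 2026.
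\bibitem{Morina21} G.~Morina. PhD thesis, University of Warwick, 2021.
\bibitem{MR78} M.~Mussa, S.~Rosen. Monopoly and product quality. \emph{J. Economic Theory}, 18(2), 1978.
\bibitem{Myerson81} R.~Myerson. Optimal auction design. \emph{Math. Oper. Res.}, 6(1), 1981.
\bibitem{PST95} S.~Plotkin, D.~Shmoys, \'E.~Tardos. Fast approximation algorithms for fractional packing and covering problems. \emph{Math. Oper. Res.}, 20(2), 1995.
\bibitem{RC98} J.-C. Rochet, P.~Chon\'e. Ironing, sweeping, and multidimensional screening. \emph{Econometrica}, 66(4), 1998.
\bibitem{Roughgarden15} T.~Roughgarden. Intrinsic robustness of the price of anarchy. \emph{J. ACM}, 62(5), 2015.
\bibitem{Yao15} A.~C.-C. Yao. An $n$-to-$1$ bidder reduction for multi-item auctions and its applications. \emph{SODA}, 2015.
\bibitem{Zinkevich03} M.~Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. \emph{ICML}, 2003.
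\end{thebibliography}

\appendix

\section{Omitted Proofs from Section~\ref{sec:border}}\label{app:border}

\begin{proof}[Proof of Lemma~\ref{lem:descent}]
Start with $\phi^1=0$. In round $r$, draw a fresh profile $s^r$ and fresh random bits for $A$, and store these bits and the vector $\phi^r(s^r)$. Let $\hat y_i^r(t_i)$ be block $i$ of $A(\phi_i^r(t_i),\phi_{-i}^r(s_{-i}^r))$, run with the stored bits. Put $g^r=\alpha\pi^r-\hat y^r$. Define $\phi_i^{r+1}(t_i)$ as the projection of $\phi_i^r(t_i)+(W/\sqrt J)\,g_i^r(t_i)$ on $[0,W]^n$. The claim about evaluation is immediate.

For each fixed $t_i$ this is online gradient ascent with gradients in $[-1,1]^n$. Its regret bound~\cite{Zinkevich03} gives $\sum_rg_i^r(t_i)\cdot(z-\phi_i^r(t_i))\le nW\sqrt J$ for all $z\in[0,W]^n$. Choose the best $z$ for each $t_i$, take expectations over $t_i$, and sum over $i$:
\begin{equation}\label{eq:regret}
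W\Big\|\Big(\alpha\pi-\frac1J\sum_r\hat y^r\Big)^+\Big\|_1\le\frac1J\sum_r\ip{\phi^r}{\alpha\pi^r-\hat y^r}+\frac{NW}{\sqrt J}.
\end{equation}

Let $y^r$ be the reduced form of $t\mapsto A(\phi^r(t))$. Then $\bar Y$ is the average of the $y^r$, and $\ip{\phi^r}{y^r}\ge\alpha\wel(\phi^r)$. For fixed $i,j,t_i$, the numbers $\hat y_{ij}^r(t_i)-y_{ij}^r(t_i)$ are martingale differences bounded by $1$. Let $a=\xi/(4NW)$. By Azuma's inequality their average exceeds $a$ in absolute value with probability at most $2e^{-Ja^2/2}$. By Fubini's theorem and Markov's inequality, except with probability $(2N/a)e^{-Ja^2/2}$, the types where this happens have measure at most $a$ for every $(i,j)$. In that case $\|\frac1J\sum_r(\hat y^r-y^r)\|_1\le2Na$.

The numbers $\ip{\phi^r}{y^r-\hat y^r}$ are martingale differences bounded by $NW$. So their average is at most $NWa$, except with probability $e^{-Ja^2/2}$. Take $J\ge1/a^2$ large enough that the failure probabilities sum to at most $\eta$. Replacing $\hat y^r$ by $y^r$ in \eqref{eq:regret} now gives \eqref{eq:descent}, with total error $4NWa=\xi$.
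\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exact}]
Let $a=\epsilon/(2N(m+4))$ and $d_i(t_i)=\max_j(\pi_{ij}(t_i)-\bar Y_{ij}(t_i))^+$. By assumption $\sum_i\E[d_i]\le a^2$.

\emph{Flagging.} Given a report $t_i$, simulate $Y$ against fresh opponents to estimate $\bar Y_i(t_i)$. Use enough samples that all coordinates are accurate to within $a$ with probability at least $1-a$. Flag bidder $i$ if the estimate of some coordinate $j$ is below $\pi_{ij}(t_i)-2a$. Let $q_i(t_i)$ be the probability of a flag. If $d_i(t_i)\le a$ then $q_i(t_i)\le a$, and if $d_i(t_i)>3a$ then $q_i(t_i)\ge1-a$. With Markov's inequality, this gives
\[
\sum_i\E[q_i]\le(m+1)a,\qquad (1-q_i(t_i))\,d_i(t_i)\le3a\quad\text{for every }t_i .
\]

\emph{Allocating.} If nobody is flagged, run $Y$. If only $i$ is flagged, give her a draw from her lottery with mean $\pi_i(t_i)$, and give the others nothing. Otherwise allocate nothing.

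Fix any report $t_i$, and let the others be truthful. Bidder $i$'s flag is independent of the others' types and flags and of the run of $Y$. Some other bidder is flagged with probability at most $(m+1)a$. So she receives item $j$ with probability at least
\[
q_i\pi_{ij}+(1-q_i)\bar Y_{ij}-(m+1)a\ \ge\ \pi_{ij}-(m+4)a\ =\ \pi_{ij}-\frac{\epsilon}{2N}.
\]
With probability $\epsilon$, discard this allocation and use a uniformly random unit vector instead. The probability $z$ that she receives $j$ now satisfies $z\ge x+\epsilon/(2N)$, where $x=(1-\epsilon)\pi_{ij}(t_i)$.

\emph{Thinning.} We use the following Bernoulli factory (\cite{Morina21}; see~\cite[Section 2.3]{BMMP24}). Given $\kappa>0$ and coins of biases $x$ and $z\ge x+\kappa$, it produces a coin of bias exactly $x/z$, using $O(1/(z\kappa))$ flips in expectation. We know $x$, and we can flip a $z$-coin by simulating the procedure above on $t_i$ and fresh opponents. If bidder $i$ was allocated $j$, let her keep it with probability $x/z$. The result is feasible by downwards closure, and her interim allocation is exactly $(1-\epsilon)\pi_i(t_i)$. Charge her $(1-\epsilon)p_i(t_i)$.
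\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:border}]
Apply Lemma~\ref{lem:descent} with $W=1$, $\xi=\xi_0(\epsilon)/2$ and $\pi^r=\pi$ for all $r$. This gives $\|(\alpha\pi-\bar Y)^+\|_1\le\xi_0(\epsilon)$. Now apply Lemma~\ref{lem:exact} to $\alpha M$.
\end{proof}

\section{Omitted Proofs from Section~\ref{sec:costs}}\label{app:costs}

\begin{proof}[Proof of Lemma~\ref{lem:regular}]
The first term of \eqref{eq:penalty} is a Moreau envelope, so it is convex with $L$-Lipschitz gradient. Also $R\ge0=R(0)$. Hence $R$ is regular, and so is $h$.

Setting a coordinate $y_k$ to zero does not increase $R$, because we may set $u_k$ to zero as well. So the strictly convex function $y_k\mapsto R(y)$ is minimized at $0$, and $\partial_kR(y)$ has the same sign as $y_k$ (positive, zero or negative). Since $\nabla h$ inverts $\nabla R$, the derivative $\partial_kh(w)$ has the sign of $w_k$. By averaging, $\partial_jG_\nu(z)$ has the sign of $z_j$, and in particular $\nabla G_\nu(0)=0$. The quadratic bounds pass from $h$ to $G_\nu$, so $G_\nu$ and $c_\nu$ are regular. Inverting once more, $\partial_jc_\nu(x)$ has the sign of $x_j$.
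\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:costs}]
Apply the quadratic bounds for $h$ at $\phi(t)$ in direction $\psi(t)$, and take expectations. As $\E|\psi(t)|^2=\|\psi\|^2$, we see that $\Psi$ is regular, and that $\nabla\Psi(\phi)$ is the reduced form of $t\mapsto\nabla h(\phi(t))$. So $C$ is regular, and $\phi=\nabla C(\pi)$ gives $\bar Y=\pi$. Then
\[
C(\pi)=\ip\phi\pi-\Psi(\phi)=\E[\phi(t)\cdot Y-h(\phi(t))]=\E[R(Y)],
\]
which proves (a). The bidders are independent, so $\bar Y_i(t_i)=\nabla G_\nu(\phi_i(t_i))$. Inverting this proves (b).

For (c), fix $t_i$ and $z\in\R^n$. By the definition of $h$,
\[
h(z,\phi_{-i}(t_{-i}))\ \ge\ z\cdot Y_i'+\phi_{-i}(t_{-i})\cdot Y_{-i}-R(Y').
\]
Average over $t_{-i}$, rearrange, and maximize over $z$. This gives
\[
c_i^\pi(\bar Y_i'(t_i))\ \le\ \E_{t_{-i}}\big[R(Y')-\phi_{-i}(t_{-i})\cdot Y_{-i}+h(0,\phi_{-i}(t_{-i}))\big].
\]
When $Y'=Y$ the first inequality is tight at $z=\phi_i(t_i)$, so the second is an equality. Subtract that equality and average over $t_i$.
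\end{proof}

\section{Omitted Proofs from Section~\ref{sec:revenue}}\label{app:revenue}

\begin{proof}[Proof of Proposition~\ref{prop:search}]
Write $\prof$ for profit under the current true cost $c_i^\pi$. Each estimate in Step 2 is within $\tau$ of $\prof(M_i')-\prof(M_i)$.

\emph{Termination.} The potential $\rev(M)-C(\pi)$ starts at $0$ and never exceeds $N$. If $M_i$ is updated, then $\prof(M_i')-\prof(M_i)\ge\tau$. Let $\phi=\nabla C(\pi)$. Convexity of $c_i^\pi$ and Lemma~\ref{lem:costs}(b) give
\[
\rev(M_i')-\rev(M_i)-\E[\phi_i\cdot(\pi_i'-\pi_i)]\ \ge\ \tau .
\]
Since $C$ is regular, the update raises the potential by at least $\gamma\tau-\Lambda\gamma^2n/2=\tau^2/(2\Lambda n)$. This bounds the number of updates.

\emph{Feasibility.} The final potential is nonnegative, so $\E[R(Y)]\le\rev(M)\le N$ by Lemma~\ref{lem:costs}(a). Hence $\E[\Phi(U)]\le\rev(M)$ and $\E|Y-U|^2\le2N/L$. As $\bar Y=\pi$, the Cauchy--Schwarz inequality gives \eqref{eq:feasible}.

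\emph{Revenue.} Under the true cost, the solver's output has profit at least $(1-\delta)\sup\prof-3\tau/2$. At termination it beats $M_i$ by less than $3\tau$. Compare with the menu $M_i^\rho=(1-\rho)M_i+\rho M_i^*$, whose allocation we call $\pi_i^\rho$. Costs are nonnegative, so
\[
\prof(M_i)\ \ge\ (1-\delta)\prof(M_i^\rho)-5\tau\ \ge\ \prof(M_i^\rho)-\delta\,\rev(M_i^\rho)-5\tau .
\]
We may assume $\rev(M)\le\opt$, and then $\sum_i\rev(M_i^\rho)\le\opt$. Summing over $i$,
\[
\rho\,(\opt-\rev(M))\ \le\ \sum_i\E\big[c_i^\pi(\pi_i^\rho)-c_i^\pi(\pi_i)\big]+\delta\,\opt+5m\tau .
\]
Let $Y^{(i)}(t)$ be $Y(t)$ with block $i$ replaced by $(1-\rho)Y_i(t)+\rho X_i^*(t)$. Block $i$ of its reduced form is $\pi_i^\rho$. By Lemma~\ref{lem:costs}(c) and stability, the sum on the right is at most $\E\sum_i(R(Y^{(i)})-R(Y))\le\rho\sigma$. This proves \eqref{eq:revenue}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stable}]
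The term $|y|^2/(2L)$ is a sum of convex functions of the blocks. It therefore contributes at most $\rho|X|^2/(2L)\le\rho N/(2L)$. It remains to bound the contribution of the first term of \eqref{eq:penalty}, which we call $R_0$.

(i) Here $R_0(y)=\frac L2\mathrm{dist}(y,P)^2$, and its gradient is $L$-Lipschitz. Convexity gives $\nabla R_0(y)\cdot(X-y)\le-R_0(y)$, and the triangle inequality gives $|X-y|^2\le2N+4R_0(y)/L$. So
\[
\sum_i\big(R_0(y^{(i)})-R_0(y)\big)\le\rho\nabla R_0(y)\cdot(X-y)+\frac{L\rho^2}{2}|X-y|^2\le(2\rho^2-\rho)R_0(y)+\rho^2LN\le\frac{\rho N}{L}.
\]

In the other two cases $Q=\prod_iP_i$. With $u=u(y)$ we then have $u^{(i)}\in Q$ and $|y^{(i)}-u^{(i)}|\le|y-u|$. So it suffices to bound $\sum_i(\Phi(u^{(i)})-\Phi(u))$, and we do this one constraint at a time.

(ii) Fix $k$. Let $v_i$ and $x_i$ be the contributions of block $i$ to $\ell=a_k\cdot u$ and to $a_k\cdot X$. Then $\sum_ix_i\le1$. Also $v_i\le1$, because $u_i$ padded with zeros lies in $P$. The function $\ln f'$ is $b$-Lipschitz, so the mean value theorem gives
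\[
f(\ell+\rho(x_i-v_i))-f(\ell)\le\rho f'(\ell)\big(e^{b\rho}x_i-e^{-b\rho}v_i\big).
\]
The sum over $i$ is at most $\rho f'(\ell)(e^{b\rho}-e^{-b\rho}\ell)$. If $\ell\ge1+\epsilon$ this is nonpositive, since $e^{2b\rho}=e^{\epsilon/2}\le1+\epsilon$. Otherwise $f'(\ell)\le s$, and it is at most $2\rho s$.

(iii) Fix $j$, and let $\ell=\ell_j(u)$, $o=(\ell-1)^+$ and $d_i=X_{ij}-u_{ij}$. Then $\sum_id_i\le1-\ell$ and $\sum_id_i^2\le1+\ell\le2+o$. Since $f'(\ell)=2o$ and $f'$ is $2$-Lipschitz,
\[
\sum_i\big(f(\ell+\rho d_i)-f(\ell)\big)\le-2\rho o^2+\rho^2(2+o)\le3\rho^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:overload}]
Fix an item $j$ and sets $Z_i\subseteq T_i$. Let $q$ be the probability that $t_i\in Z_i$ for some $i$, and let $v=\sum_i\E[U_{ij}(t)\,\mathbf 1(t_i\in Z_i)]$. We claim that $(1-\epsilon)v\le q$. If $q\ge\epsilon$, then $v\le q+\E[(\ell_j(U)-1)^+]\le(1+\epsilon)q$. If $q<\epsilon$, then independence gives
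\[
v\le\sum_i\Pr[t_i\in Z_i]\le-\ln(1-q)\le\frac{q}{1-\epsilon}.
\]
This proves the claim. Apply it to $Z_i=\{t_i:\phi_{ij}(t_i)>\lambda\}$, integrate over $\lambda\ge0$, and sum over $j$. We obtain $(1-\epsilon)\ip\phi{\bar U}\le\sum_j\E[\max_i\phi_{ij}(t_i)]=\wel(\phi)$.
\end{proof}

\section{Omitted Proofs from Section~\ref{sec:runtime}}\label{app:runtime}

\begin{proof}[Proof of Lemma~\ref{lem:learn}]
Let $\phi=\nabla C(\pi)$ and $a=\xi/(3\Lambda^3\sqrt m)$. Let $\mathcal B\subset\R^n$ be the ball of radius $\Lambda\sqrt n$ about $0$. Start with $\phi^0=0$. In round $r$, let $\hat\nu_i^r$ be the empirical distribution of $\phi_{-i}^r(t_{-i})$ over fresh sampled profiles, store it, and define
\[
\phi_i^{r+1}(t_i)=\phi_i^r(t_i)-\frac1\Lambda\Big(\nabla G_{\hat\nu_i^r}\big(\phi_i^r(t_i)\big)-\pi_i(t_i)\Big).
\]
To evaluate $\phi_i^r$ at a new type we compute $\pi_i(t_i)$ and replay $r$ steps against the stored distributions. This takes time polynomial in $r$ and the sample size. By regularity $|\phi_i^{r+1}(t_i)|\le(1-\Lambda^{-2})|\phi_i^r(t_i)|+\sqrt n/\Lambda$, so all values stay in $\mathcal B$.

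Let $\nu_i^r$ be the true distribution of $\phi_{-i}^r(t_{-i})$. On $\mathcal B^m$ the map $\nabla h$ is $\Lambda$-Lipschitz and bounded by $\Lambda^2\sqrt N$. Apply Hoeffding's inequality and a union bound over an $a/(4\Lambda)$-net of $\mathcal B$. With polynomially many samples per round, we have with probability $1-\eta$ that
\begin{equation}\label{eq:uniform}
|\nabla G_{\hat\nu_i^r}(z)-\nabla G_{\nu_i^r}(z)|\le a\qquad\text{for all }z\in\mathcal B,\text{ all }i\text{ and all rounds }r.
\end{equation}

With $\nu_i^r$ in place of $\hat\nu_i^r$, the update would be the map $\psi\mapsto\psi-(\nabla\Psi(\psi)-\pi)/\Lambda$ on $\mathcal H$. This map fixes $\phi$ and is $(1-\Lambda^{-2})$-Lipschitz. Hence
\[
\|\phi^{r+1}-\phi\|\le(1-\Lambda^{-2})\|\phi^r-\phi\|+\sqrt m\,a/\Lambda .
\]
Since $\|\phi\|\le\Lambda\sqrt N$, after $r=\lceil\Lambda^2\ln(\sqrt n/a)\rceil$ rounds we have $\|\phi^r-\phi\|\le2\Lambda\sqrt m\,a$. Output the distributions $\hat\nu_i^r$.

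Let $\nu_i$ be the distribution of $\phi_{-i}(t_{-i})$. By \eqref{eq:uniform} and the Lipschitz bound on $\nabla h$, the gradients of $G_{\hat\nu_i^r}$ and $G_{\nu_i}$ differ on $\mathcal B$ by at most $a+\Lambda\|\phi^r-\phi\|\le\xi/\Lambda$. For $x\in[0,1]^n$ the point $z=\nabla\hat c_i(x)$ lies in $\mathcal B$, so $|\nabla G_{\nu_i}(z)-x|\le\xi/\Lambda$. Applying the $\Lambda$-Lipschitz map $\nabla c_i^\pi$ gives $|z-\nabla c_i^\pi(x)|\le\xi$.
\end{proof}

\section{Omitted Proofs from Section~\ref{sec:theorems}}\label{app:theorems}

Each proof invokes the earlier procedures polynomially many times, and we divide $\eta$ among the invocations. In Theorems~\ref{thm:packing} and~\ref{thm:additive} it suffices to prove the claim up to constant factors in $\epsilon$ and $\zeta$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\epsilon=\zeta/(4N)$, and use penalty (i). The welfare algorithm optimizes any linear function over $Q=P$, by dropping the coordinates of negative weight. Choose a polynomial $L$ with $2N/L\le\zeta/4$ and $N\sqrt{2/L}\le\xi_0(\epsilon)/2$. Let $\delta=\tau=\rho\zeta/(20N)$. Since $\opt\le N$, inequality \eqref{eq:revenue} gives $\rev(M)\ge\opt-3\zeta/4$. The rule $U$ takes values in $P$, so $\pi$ is $\xi_0(\epsilon)/2$-feasible by \eqref{eq:feasible}. Proposition~\ref{prop:border} implements $(1-\epsilon)M$, at a further loss of at most $\zeta/4$.
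\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:packing}]
Use penalty (ii) with $s=\min\{\zeta/(8K),\ \xi_0(\epsilon)/(4N^2)\}$. Choose a polynomial $L$ with $N/(2L)\le\zeta/4$ and $N\sqrt{2/L}\le\xi_0(\epsilon)/4$. Let $\delta=\epsilon\rho=\epsilon^3/(8\ln(1/s))$ and $\tau=\rho\zeta/(10m)$. By \eqref{eq:revenue}, $\rev(M)\ge(1-\epsilon)\opt-\zeta$.

Let $o(t)=\sum_k(a_k\cdot U(t)-1-2\epsilon)^+$. We have $f'(\ell)=1/s$ for $\ell\ge1+2\epsilon$, so $o\le s\,\Phi(U)$, and $\E[o]\le sN$ by \eqref{eq:feasible}. The rule $X=U/(1+2\epsilon+o)$ takes values in $P^+$, and every coordinate of $U/(1+2\epsilon)-X$ is at most $o$. Therefore
\[
\Big\|\Big(\frac{\pi}{1+2\epsilon}-\bar X\Big)^+\Big\|_1\le N\sqrt{2/L}+sN^2\le\frac{\xi_0(\epsilon)}2 .
\]
Proposition~\ref{prop:border}, applied to $M/(1+2\epsilon)$, gives revenue at least $(1-4\epsilon)\alpha\,\opt-\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:additive}]
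Let $\kappa=\epsilon^4/3$, $\rho=\epsilon^5/9$, $\delta=\epsilon\rho$ and $\tau=\rho\zeta/(10m)$. Choose a polynomial $L$ with $N/L\le\zeta$ and $N\sqrt{2/L}\le\xi_0(\epsilon)/2$. We build one candidate for each guess $V$ of the optimal revenue, where $V$ ranges over the positive multiples of $\zeta$ up to $N+\zeta$.

\emph{Balancing the items.} Given a probability vector $\omega$ on the items, run the search with penalty (iii) and $S_j=V\omega_j/\kappa$. Then $\sigma=\epsilon V+N/(2L)$. Let $e_j=\E[f(\ell_j(U))]\in[0,m^2]$. Proposition~\ref{prop:search} gives
\begin{equation}\label{eq:run}
\rev(M)\ge(1-\epsilon)\opt-\epsilon V-\zeta,\qquad \sum_j\omega_je_j\le\kappa\,\rev(M)/V .
\end{equation}
We can estimate each $e_j$ to within $\kappa/4$ (Section~\ref{sec:runtime}). Repeat the search $\poly(N,1/\kappa)$ times, choosing $\omega$ by multiplicative weights with these estimates as gains, so that the average regret is at most $\kappa/2$~\cite{FS97}.

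From now on let $M$ and $U$ denote the averages over these runs. The revenue bound in \eqref{eq:run} and the bound on $\|\pi-\bar U\|_1$ in \eqref{eq:feasible} still hold. By the regret bound and the convexity of $f$,
\[
\E[f(\ell_j(U))]\le\kappa\,\rev(M)/V+\kappa\qquad\text{for every }j .
\]

\emph{Scaling.} Obtain an estimate $\hat V\ge0$ of $\rev(M)$ to within $\epsilon V$, and let $\theta=V/\max\{V,\hat V\}$. Then
\[
\min\{\rev(M),(1-\epsilon)V\}\le\theta\,\rev(M)\le2V .
\]
As $f$ is convex and $f(0)=0$, we get $\E[f(\ell_j(\theta U))]\le3\kappa=\epsilon^4$. Hence $\E[(\ell_j(\theta U)-1)^+]\le\epsilon^2$. By Lemma~\ref{lem:overload} and \eqref{eq:feasible}, the candidate $(1-\epsilon)\theta M$ is $\xi_0(\epsilon)/2$-feasible, whatever the guess $V$.

Some guess lies in $[\opt,\opt+\zeta]$, and for it $\theta\,\rev(M)\ge(1-2\epsilon)\opt-2\zeta$. By sampling, select a candidate whose revenue is within $\zeta$ of the best. Apply Proposition~\ref{prop:border} to it, with $\alpha=1$. The revenue is at least $(1-4\epsilon)\opt-3\zeta$.

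\emph{Removing the costs.} Penalty (iii) is a sum over items. So are $h$, $G_\nu$ and $c_\nu$, which proves separability. Given such a cost $c=\sum_jc_j$, take $k\ge2n\Lambda/\tau$. Let $\tilde c_j$ interpolate $c_j$ linearly between multiples of $1/k$, with slopes $0\le s_{j1}\le\cdots\le s_{jk}\le\Lambda$. Then $\tilde c=\sum_j\tilde c_j$ satisfies $c\le\tilde c\le c+\tau/2$ on the cube. Consider the slicing given by these slopes.

A mechanism $(x_{jl},p')$ for the slicing defines
\[
\pi_j=\frac1k\sum_lx_{jl},\qquad p=p'+\frac1k\sum_{j,l}s_{jl}x_{jl}.
\]
Every type has the same utility for every report in the two mechanisms. So $(\pi,p)$ is a menu if $p'\ge0$. Since the slopes are increasing, $p-\tilde c(\pi)\ge p'$.

Conversely, given a menu, fill the slices of each item in order and charge $p'=p-\tilde c(\pi)$. This is an incentive compatible and IR mechanism for the slicing, with revenue equal to the menu's profit under $\tilde c$. If some prices are negative, delete those options and let the affected types choose from the closure of the rest, or abstain. This does not lower revenue. Thus the optimal revenue of the slicing is at least $\sup\prof_c-\tau/2$, and the stated algorithm yields a $(1-\delta,\tau)$-solver.
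\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ab}]
Let $\epsilon=\zeta/(3N)$, $\xi=m\tau=\zeta/3$ and $W=(N+1)/\xi_0(\epsilon)$. Run the procedure of Lemma~\ref{lem:descent}, answering $\phi^r$ with the menus $M^r$ that the solvers return on the costs $\phi_i^r$. Since $\ip{\phi^r}{\pi^*}\le\wel(\phi^r)$ and $\wel(\phi^r)\ge0$,
\[
\rev(M^r)-\ip{\phi^r}{\pi^r}\ \ge\ \beta\big(\opt-\ip{\phi^r}{\pi^*}\big)-m\tau\ \ge\ \beta\,\opt-\wel(\phi^r)-m\tau .
\]
Let $M$ be the average of the $M^r$. Substituting into \eqref{eq:descent},
\[
0\ \le\ W\,\|(\alpha\pi-\bar Y)^+\|_1\ \le\ \alpha\,\rev(M)-\alpha\beta\,\opt+\frac{2\zeta}3\ \le\ N+1 .
\]
This shows both that $\rev(\alpha M)\ge\alpha\beta\,\opt-2\zeta/3$ and that $\|(\alpha\pi-\bar Y)^+\|_1\le\xi_0(\epsilon)$. Lemma~\ref{lem:exact} implements $(1-\epsilon)\alpha M$, at a further loss of at most $\zeta/3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:features}]
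Incentive constraints now link only types with the same $z_i$. The Monopoly Problem therefore splits into one problem for each $z_i$. Each is the maximization of a smooth concave function of $k(n+1)$ variables over a rational polytope. The welfare algorithm gives a separation oracle for $P_i$, and hence exact linear optimization over this polytope~\cite{GLS88}. Polynomially many Frank--Wolfe steps then give an exactly feasible rational point within $\tau$ of the optimum. Its allocations can be decomposed into lotteries over $\F_i$ in polynomial time~\cite{GLS88}.

The solver returns the procedure that carries out this deterministic computation for the feature vector it is given. This is a $(1,\tau)$-solver, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
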